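\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\setlist[enumerate,1]{label={\rm(\arabic*)},ref={\rm\arabic*}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Griff}{\operatorname{Griff}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\lra}{\longrightarrow}

\title{Regular homomorphisms of unbounded rank in positive characteristic}
\author{Claude}
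\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the product of three elliptic curves and a curve of genus two with algebraically independent moduli, over an algebraically closed field of characteristic $p>2$. We show that the group of algebraically trivial codimension $3$ cycles on $X$ maps onto abelian varieties of arbitrarily large dimension, by homomorphisms that are regular up to Frobenius. Hence algebraic representatives need not exist in the category of perfect schemes. Along the way we prove, without assuming the Tate or standard conjectures, that the Griffiths group of the product of the three elliptic curves has a free direct summand of infinite rank.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field $K$, and let $A^i(X)\subset\CH^i(X)$ be the group of algebraically trivial classes. A homomorphism $\phi\colon A^i(X)\to B(K)$ to the points of an abelian variety is \emph{regular}, see \cite{samuel}, if for every smooth pointed variety $(T,t_0)$ and every $Z\in\CH^i(T\times X)$, the map
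\begin{equation}\label{eq:regular}
T(K)\lra B(K),\qquad t\longmapsto\phi(Z_t-Z_{t_0})
\end{equation}
is induced by a morphism. A universal regular homomorphism is called an algebraic representative. For $i=1$ and $i=\dim X$, it is given by the Picard and Albanese varieties.

Murre \cite{murre}, building on H.~Saito \cite{saito}, proved that an algebraic representative exists for $i=2$. The point is to bound $\dim B$ for surjective $\phi$. The bound comes from the Gersten conjecture for \'etale cohomology \cite{BO} and the Merkurjev--Suslin theorem, which embed the torsion of $\CH^2(X)$ into cohomology. Schreieder \cite{Sch-refined} extended much of this codimension $2$ theory to arbitrary codimension, and his moving lemma \cite{Sch-moving} shows that the resulting invariants, including the transcendental Abel--Jacobi maps on torsion cycles, are motivic. Murre's theorem is not among the results that were extended in this way; see \cite{ACV} for a recent account of the problem.

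The problem matters most in characteristic $p$, where there are no intermediate Jacobians and algebraic representatives are meant to replace them. In this paper we show that there the dimension bound fails in codimension $3$, once purely inseparable morphisms are inverted.

\subsection{Main result}
Let $K$ have characteristic $p>0$. We say that $\phi$ is \emph{regular up to Frobenius} if each map \eqref{eq:regular} is induced by a morphism of the perfections. Equivalently, its composition with the Frobenius $B\to B^{(p^r)}$ is induced by a morphism for some $r\geq0$.

\begin{theorem}\label{thm:main}
Let $K$ be an algebraically closed field of characteristic $p>2$. Let $E_1,E_2,E_3$ be elliptic curves and let $C$ be a curve of genus $2$ over $K$, whose six moduli are algebraically independent over $\F_p$. Put $W=E_1\times E_2\times E_3$ and $J=\Jac(C)$. Then for every $n$ there is a surjective homomorphism
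$$
A^3(W\times C)\lra J(K)^n
$$
that is regular up to Frobenius.
\end{theorem}

\begin{corollary}\label{cor:no-rep}
Let $K$ be algebraically closed of transcendence degree at least $6$ over $\F_p$, with $p>2$, and let $3\leq i\leq d-1$. Then there is a smooth projective $K$-variety $X$ of dimension $d$ such that, among the homomorphisms from $A^i(X)$ to abelian varieties that are regular up to Frobenius, none is universal.
\end{corollary}

These are all the codimensions that are not covered by the constructions of Picard, Albanese, and Murre. We do not obtain a bound for the exponent $r$ that is uniform in the family $Z$. Our results therefore do not decide whether a universal object exists in characteristic $p$ if one insists on $r=0$.

\subsection{Free summands of Griffiths groups}
The homomorphisms in Theorem \ref{thm:main} come from linear forms on the Griffiths group of $W$. Let $\Lambda$ be the quotient of $\CH^2(W)$ by the classes whose $\ell$-adic Abel--Jacobi invariant with coefficients in $H^1(E_1)\otimes H^1(E_2)\otimes H^1(E_3)$ is torsion; see Section \ref{subsec:AJ}.

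\begin{theorem}\label{thm:free}
The group $\Lambda$ is independent of $\ell\neq p$, and it is free abelian of infinite rank. In particular, $\Griff^2(W)$ has a free direct summand of infinite rank.
\end{theorem}

The situation over $\bar\F_p$ is quite different; there Scavia and Suzuki \cite{SS} find the $\ell$-primary Griffiths group $(\Q_\ell/\Z_\ell)^2$, for $\ell>3$, on the cube of an ordinary Fermat cubic. Given Theorem \ref{thm:free}, Theorem \ref{thm:main} is a consequence of the following.

\begin{theorem}\label{thm:retraction}
For every homomorphism $\lambda\colon\Lambda\to\Z$, there is a homomorphism $\phi_\lambda\colon A^3(W\times C)\to J(K)$, regular up to Frobenius, such that
$$
\phi_\lambda(z\times P)=\lambda(z)P\qquad\text{for all $z\in\CH^2(W)$ and $P\in J(K)$.}
$$
\end{theorem}

These homomorphisms are unrelated to the cohomology of $W\times C$ in degree $5$.

\begin{corollary}\label{cor:bloch}
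For $\ell\neq p$, the homomorphisms in Theorem \ref{thm:main} can be chosen to map the kernel of Bloch's map $A^3(W\times C)[\ell^\infty]\to H^5(W\times C,\Q_\ell/\Z_\ell(3))$ onto $J(K)[\ell^\infty]^n$.
\end{corollary}

The closest earlier result is due to Schoen \cite{schoen}. He proved injectivity theorems for the exterior product with points on an elliptic curve with transcendental modulus, and deduced that the torsion of Chow groups can have infinite corank; see also \cite{RS}. Theorem \ref{thm:retraction} shows that such products are detected by homomorphisms that are defined on all of $A^3$ and vary algebraically in families. Ottem and Suzuki \cite{OS} showed that the complex Abel--Jacobi map need not be universal; in their examples it is lifted along an isogeny.

Our proof of Theorem \ref{thm:free} uses the descent argument of Bloch and Esnault \cite{BE}, degeneration to Tate curves as in work of Gabber \cite{gabber} and Diaz \cite{diaz}, and Nori's idea \cite{nori} of separating isogeny translates of a cycle by their ramification; \textit{cf.} \cite{BST}. To prove Theorem \ref{thm:retraction}, we use $\lambda$ to assign to a cycle on $W\times C$ a degree on every curve in a fibred surface with generic fibre $C$. We then show that for algebraically trivial cycles these are the degrees of a divisor.

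\section{Preliminaries}

\subsection{Conventions}
We keep the notation of Theorem \ref{thm:main}. Let $j_i=j(E_i)$, and fix a model of $E_i$ over $\F_p(j_i)$. Let $k_1\subset k\subset K$ be the algebraic closures of $\F_p(j_2,j_3)$ and $\F_p(j_1,j_2,j_3)$. We also write $W$ for its models over subfields of $K$.

The letter $F$ denotes a finitely generated field over which the objects at hand are defined, and $G_F$ is its absolute Galois group. Cohomology over $F$ is continuous \'etale cohomology \cite{jannsen}. For an algebraically closed field $\Omega$, we put
$$
\mathbf H^1(\Omega,M):=\varinjlim_{F\subset\Omega}H^1(F,M).
$$
For $F\subset F'$, the image of $G_{F'}\to G_F$ is open. The transition maps are therefore injective if $M$ is a $\Q_\ell$-representation, or if $M$ is a $\Z_\ell$-lattice in which no open subgroup has invariants. If $U$ is a smooth scheme with function field $F$, then $H^1(U,M)\to H^1(F,M)$ is injective.

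\subsection{Abel--Jacobi invariants}\label{subsec:AJ}
For a pointed smooth projective curve $(D,x)$, let $\pi_D=\Delta-D\times x-x\times D$ be the projector onto $H^1$. A class on a product of pointed curves is \emph{reduced} if it is fixed by all these projectors. We put $\pi_W=\pi_{E_1}\times\pi_{E_2}\times\pi_{E_3}$. We identify $\Hom(\Jac D,\Jac D')$ with the group of reduced divisor classes on $D\times D'$, on which the intersection form is negative definite.

Let $\ell\neq p$, and let $Z$ be a cycle of codimension $c$ on $D_1\times\dots\times D_{2c-1}$ over $\Omega$. The reduced part of its cycle class over $F$ defines
$$
\nu_\ell(Z)\in\mathbf H^1\bigl(\Omega,H^1(D_1,\Z_\ell)\otimes\dots\otimes H^1(D_{2c-1},\Z_\ell)(c)\bigr).
$$
For $c=1$ this is the Kummer class. For one-cycles on $W$, the coefficients are
$$
H_\ell:=H^1(E_1,\Z_\ell)\otimes H^1(E_2,\Z_\ell)\otimes H^1(E_3,\Z_\ell)(2).
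$$
When $\ell$ is fixed, we write $H=H_\ell\otimes\Q$ and $\nu=\nu_\ell\otimes\Q$.

\subsection{Monodromy}
By theorems of Igusa, see \cite{KM}, the Galois group of $\bar\F_p(j_i)$ acts on $T_\ell E_i$ through all of $\mathrm{SL}_2(\Z_\ell)$ up to sign. It acts on $T_pE_i=\varprojlim E_i[p^n](k)$ through all of $\Z_p^\ast$ up to sign. In particular, $H$ is an irreducible representation of $G_F$ for every $F\ni j_1,j_2,j_3$. Call a discrete valuation $v$ of such a field \emph{cuspidal} if $v(j_i)<0$ for all $i$.

\begin{lemma}\label{lem:echelon}
Let $M$ be a $\Q_\ell$-representation of $G_F$, and let $v$ be cuspidal. Assume that $M$ has a finite $G_F$-stable filtration such that $(\sigma-1)^3=0$ on the graded pieces, for all $\sigma$ in an open subgroup of the inertia group of $v$. Then $(H\otimes M)^{G_F}=0$. This applies to $M=H^1(Y_{\bar F},\Q_\ell(n))$ if $Y$ is smooth or a proper curve.
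\end{lemma}

\begin{proof}
The $E_i$ become Tate curves over a finite extension of $F_v$. Every open subgroup of inertia thus contains an element $\sigma$ that acts on each $H^1(E_i)$ by a non-trivial unipotent matrix, and then $(\sigma-1)^3\neq0$ on $H^\vee$. Since $H^\vee$ is irreducible, it has no non-zero map to $M$. In the last assertion, $M$ is built from subquotients of Tate modules of abelian varieties and from representations on which inertia acts through a finite group. So it follows from the semistable reduction theorem.
\end{proof}

If $T$ is a smooth projective curve and $Z\in\CH^2(T\times W)$, then the reduced class of $Z$ lies in $(H^1(T)\otimes H)^{G_F}=0$. Hence $\nu$ vanishes on algebraically trivial cycles on $W$. Cycles modulo algebraic equivalence do not change under extensions of algebraically closed fields. It follows that
$$
\Lambda=\CH^2(W_\Omega)/\ker\nu
$$
is the same for all algebraically closed fields $\Omega\supset k$.

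\section{The Griffiths group of $W$}

In this section we work over $k$ and prove Theorem \ref{thm:free}.

\subsection{A $p$-adic invariant}
Let $U$ be a smooth affine $\F_p$-scheme with function field in $k$, over which the $E_i$ are ordinary elliptic schemes, and put $T_i=T_pE_i$. Over the perfection of $U$, we have $E_i[p^n]=(T_i/p^n)\times(T_i^\vee\otimes\mu_{p^n})$. The class of the torsor $p^n\colon E_i\to E_i$ accordingly has two components
$$
\chi_i\in H^1(E_i,T_i/p^n),\qquad\gamma_i\in H^1_{\mathrm{fppf}}(E_i,T_i^\vee\otimes\mu_{p^n}).
$$
Let $g\colon D\to U$ be a smooth proper curve with a morphism to $W$. The degree of line bundles gives a trace map $Rg_\ast\mu_{p^n}\to\Z/p^n[-2]$ in the flat topology, which we denote by $\int_D$. Passing to the limit over $n$, we obtain
$$
\nu_p(D):=\Bigl(\int_D\chi_1\gamma_2\chi_3,\ \int_D\chi_1\chi_2\gamma_3\Bigr)\in H^1(U,H_p),
$$
where $H_p:=(T_1\otimes T_2^\vee\otimes T_3)\oplus(T_1\otimes T_2\otimes T_3^\vee)$. Applied to the normalizations of the integral curves in $W$, this defines a homomorphism $\nu_p\colon Z_1(W)\to\mathbf H^1(k,H_p)$. For every prime $\ell$, including $p$, we regard $\nu_\ell$ as a homomorphism on the group of cycles $Z_1(W)$. It is equivariant for $\Aut(k/\F_p(j_1,j_2,j_3))$.

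\subsection{Specialization to isogenous curves}\label{subsec:models}
Fix a finitely generated subgroup $M\subset Z_1(W)$. Its cycles are defined over the function field of a curve over $k_1$. Spreading out, we may choose $U$ as above such that the components of these cycles, and their normalizations, are defined over $U$, and such that the following hold:
\begin{itemize}
\item $U$ is the complement of disjoint sections in a smooth projective curve with geometrically connected fibres over a smooth $\F_p$-variety $V$, whose function field is finite over $\F_p(j_2,j_3)$;
\item $E_2$ and $E_3$ are ordinary elliptic schemes over $V$;
\item $E_1$ is semistable along the removed sections, and $j_1$ is non-constant on every fibre of $U\to V$.
\end{itemize}
Consider pairs $(u,\delta)$, where $u$ is a point of $V$ with values in a finite field and $\delta\colon E_{2,u}\to E_{3,u}$ is an isogeny. The points $u$ that occur are Zariski dense, because the curves $j_3=j_2^{p^n}$ are dense in the plane. Let $F_u$ be the function field of the fibre $U_u$. For $z\in M$, let
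$$
P_{u,\delta}(z)\in E_1(F_u)
$$
be the sum of the points of the divisor $\pr_{1\ast}(z_u\cdot\pr_{23}^\ast\delta)$ on $E_1$.

For every prime $\ell$, the projection formula shows that the Kummer class of this point is
\begin{equation}\label{eq:kummer}
c_\delta\bigl(\nu_\ell(z)|_{U_u}\bigr)\in H^1(F_u,T_\ell E_1),
\end{equation}
where $c_\delta\colon H_\ell\to T_\ell E_1$ is, up to sign, the contraction with $c_1(\delta)$. For $\ell=p$, we use here that the reduced part of $H^2_{\mathrm{fppf}}(E_{2,\bar u}\times E_{3,\bar u},\Z_p(1))$ is free with basis $\gamma_2\chi_3$ and $\chi_2\gamma_3$, and that it contains $\Hom(E_{2,\bar u},E_{3,\bar u})\otimes\Z_p$; see \cite[II.5]{illusie}. The latter group has rank $2$. So for $\ell=p$ and given $\bar u$, the maps $c_\delta$ are jointly injective.

\begin{lemma}\label{lem:independence}
Let $z\in M$.
\begin{enumerate}
\item\label{item:ind-1} For any $\ell\neq p$ and any $(u,\delta)$, the class $\nu_\ell(z)$ is torsion if and only if $P_{u,\delta}(z)$ is torsion.
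\item\label{item:ind-2} If these conditions hold, then $\nu_p(z)$ is torsion.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\pi_1(U_{k_1})$ has no invariants in $H_\ell$, for any prime $\ell$. Hence the restriction map $H^1(U,H_\ell)\to H^1(U_{k_1},H_\ell)$ is injective.

\eqref{item:ind-1} The restriction of $\nu(z)$ is a $\pi_1(V)$-equivariant map
\begin{equation}\label{eq:map-N}
H^1(E_2,\Q_\ell)\otimes H^1(E_3,\Q_\ell)(1)\lra H^1(U_{k_1},V_\ell E_1).
\end{equation}
Here $V_\ell E_1$ is tame along the boundary. So its direct images on $V$ are lisse and commute with base change; see \cite[XIII]{SGA1}. The source of \eqref{eq:map-N} is irreducible. Thus the map is either zero or non-zero on $c_1(\delta)$, and the claim follows from \eqref{eq:kummer}.

\eqref{item:ind-2} By \eqref{item:ind-1}, all points $P_{u,\delta}(z)$ are torsion. By \eqref{eq:kummer}, $\nu_p(z)$ is then torsion on $U_{\bar u}$ for a dense set of points $u$. The torsion subgroup of $H^1(U_{\bar u},T_1)$ is $H^0(U_{\bar u},T_1\otimes\Q_p/\Z_p)$. The degree of $j_1$ on $U_{\bar u}$ is bounded, so by Igusa's theorem this group is killed by some $p^r$ that is independent of $u$. For each $n$, the finite \'etale torsor given by $p^r\nu_p(z)$ modulo $p^n$ therefore has a section over a dense set of geometric fibres of $U\to V$. This is a constructible condition, so it has a section over $U_{k_1}$. Hence $p^r\nu_p(z)=0$.
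\end{proof}

In particular, the kernel $Z^0$ of $Z_1(W)\to\Lambda$ does not depend on $\ell\neq p$.

\subsection{Absence of torsion}

\begin{lemma}\label{lem:no-torsion}
If $z\in Z^0$, then $\nu_\ell(z)=0$ for every prime $\ell$, including $p$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:independence}, $\nu_\ell(z)$ is torsion. So it is the coboundary $\partial\beta$ of some $\beta\in(H_\ell\otimes\Q_\ell/\Z_\ell)^{G_F}$. We show that $\beta=0$; in doing so we may enlarge $F$.

Let $v$ be a discrete valuation of $F$ such that $E_1$ and $E_3$ are Tate curves over the completion $F_v$. For a Tate curve $E_i=\Gm/q_i^\Z$, let $\chi_i\in H^1(E_i,\Z/\ell^n)$ be the class of the cover $\Gm/q_i^{\ell^n\Z}\to E_i$. For $\ell=p$, this agrees with the earlier notation. The class $\chi_i$ comes from the topological space underlying the Berkovich space of $E_i$. For a proper curve $D$ over $F_v$, this space has no cohomology in degree $2$. By the comparison theorem \cite[Section~7.1]{berkovich}, we get
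\begin{equation}\label{eq:graph}
\chi_1\chi_3=0\in H^2(D,\Z/\ell^n)
\end{equation}
for every proper curve $D\to W$ over $F_v$.

Let $\ell\neq p$. Let $v$ be any extension to $k$ of the valuation $-\deg$ on $\F_p(j_1,j_2,j_3)$, and enlarge $F$ so that all $E_i$ are Tate curves over $F_v$. Pairing with $\chi_1\chi_2\chi_3$ is a $G_{F_v}$-equivariant map $\rho_v\colon H_\ell\to\Z_\ell(-1)$. By \eqref{eq:graph},
$$
\partial(\rho_v\beta)=\int_z\chi_1\chi_2\chi_3=0\in H^1(F_v,\Z_\ell(-1)).
$$
The residue field of $F_v$ is finitely generated, so $H^0(F_v,\Q_\ell(-1))=0$. Hence $\rho_v\beta=0$. By Igusa's theorem, as $v$ varies the $\chi_i$ run independently through all primitive vectors, up to sign. Thus the $\rho_v$ generate the dual of $H_\ell$, and $\beta=0$.

Let $\ell=p$. Let $v$ extend the valuation on $\F_p(j_2)(j_1,j_3)$ given by minus the degree in $j_1,j_3$. By \eqref{eq:graph}, the first component of $\nu_p(z)$ vanishes over $F_v$. The group $G_{F_v}$ acts trivially on $T_1$ and $T_3$, and through an infinite quotient on $T_2$. So $\partial$ is injective over $F_v$ on the first component, and this component of $\beta$ is zero. Exchanging $E_2$ and $E_3$ treats the second component.
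\end{proof}

\subsection{Freeness}

\begin{proposition}\label{prop:free}
The group $\Lambda$ is free abelian.
\end{proposition}

\begin{proof}
The group $\Lambda$ is countable and torsion-free. By Pontryagin's criterion, it suffices to show that its subgroups of finite rank are finitely generated. So let $M\subset Z_1(W)$ be finitely generated, and let $\Sigma\subset\Lambda$ be the saturation of its image. Choose $U\to V$ and $(u,\delta)$ as in Section \ref{subsec:models}, and let $F$ be the function field of $U$.

Let $\Gamma$ be the group of points of $E_1$ over the perfect closure of $F_u$, modulo torsion. Since $E_1$ is non-isotrivial over the global function field $F_u$, the group $\Gamma$ is finitely generated by \cite{ghioca}. By Lemma \ref{lem:independence}, $P_{u,\delta}$ induces an injection $\Sigma\to\Gamma\otimes\Q$. We claim that its image lies in $\Gamma$.

Let $z\in Z_1(W)$ satisfy $Nz-m\in Z^0$, with $m\in M$ and $N\geq1$, and let $\ell$ be any prime. For $\sigma\in\Aut(k/F)$, we have $\sigma z-z\in Z^0$. By Lemma \ref{lem:no-torsion}, $\nu_\ell(z)$ is therefore $G_F$-invariant and $N\nu_\ell(z)=\nu_\ell(m)$. No open subgroup of $G_F$ has invariants in $H_\ell$. So the inflation-restriction sequence shows that $\nu_\ell(z)\in H^1(F,H_\ell)$. Its restriction to the kernel of $G_F\to\pi_1(U)$ is a homomorphism to $H_\ell$ that is killed by $N$, hence zero. Thus $\nu_\ell(z)\in H^1(U,H_\ell)$.

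By \eqref{eq:kummer}, the Kummer class of $P_{u,\delta}(m)$ is then divisible by $N$. Over the perfect closure of $F_u$, the cokernel of the $\ell$-adic Kummer map is a Tate module and so is torsion-free. Hence $P_{u,\delta}(m)$ is divisible by $N$ in $\Gamma\otimes\Z_\ell$. This holds for all $\ell$, which proves the claim.
\end{proof}

\subsection{Infinite rank}

\begin{proposition}\label{prop:rank}
The group $\Lambda$ has infinite rank.
\end{proposition}

\begin{proof}
\textbf{Step 1.} A pencil of curves.

Over $k_1$, write $E_2\colon y_2^2=x_2(x_2-1)(x_2-a)$ and $E_3\colon y_3^2=x_3(x_3-1)(x_3-b)$. Let $D_t$ be the smooth model of the curve $x_3=tx_2$ in $E_2\times E_3$. With $x=x_2$ and $w=y_2y_3/x$, its quotient by $(-1,-1)$ is the curve of genus one
$$
R_t\colon\quad w^2=t(x-1)(x-a)(tx-1)(tx-b).
$$
Its $j$-invariant is non-constant in $t$.

Let $\theta$ be the involution of $E_2\times E_3$ that translates both factors by $(0,0)$ and then applies $(1,-1)$. It sends $(x_2,x_3)$ to $(a/x_2,b/x_3)$, and so it maps $D_t$ to $D_{b/(at)}$. Let $t_0^2=b/a$. The curve $R_{t_0}$ is branched over $1,a,t_0^{-1},at_0$, so it is smooth with transcendental $j$-invariant. The involution $\theta$ acts by $-1$ on
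$$
\frac{dx_2\wedge dx_3}{y_2y_3}=\frac{dx\wedge dt}{w}
$$
and by $-1$ on $dt$ at $t_0$. Hence it fixes $dx/w$ on $R_{t_0}$. As $p\neq2$, it acts trivially on $\Jac R_{t_0}$.

\textbf{Step 2.} Construction of cycles.

For a prime $r\neq p$, choose $t\in k$ and an isogeny $\varphi\colon\Jac R_t\to E_1$ of degree $r$. Then $t$ is transcendental over $k_1$. After choosing an origin on $R_t$, we get a map $D_t\to R_t\to E_1$, and so a cycle $z_r\in Z_1(W)$.

We claim that $\nu(z_r)\neq0$. Let $\mathcal D\to\mathcal R\to U_{k_1}$ be the total spaces of the families $D_t$ and $R_t$ over a sufficiently small affine curve $U_{k_1}$. Up to twist and the isomorphism induced by $\varphi$, the map \eqref{eq:map-N} is the composition
$$
H^1(E_2)\otimes H^1(E_3)\lra H^2(\mathcal D)\lra H^2(\mathcal R)\lra H^1(U_{k_1},H^1(R_t)).
$$
The morphism $\mathcal D\to E_2\times E_3$ is dominant, so the kernel of the pullback on $H^2$ lies in the span of the divisor classes. Since $\Hom(E_2,E_3)=0$, the first arrow is injective. Its image is invariant under the involution of $\mathcal D$ over $\mathcal R$, so it injects into $H^2(\mathcal R)$. The kernel of the last arrow has dimension $1$, while the source of the composition has dimension $4$. This proves the claim.

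\textbf{Step 3.} Ramification.

Let $\mathfrak p$ be a place of $k$, trivial on $k_1$, above $t=t_0$. The curve $E_1$ has good reduction at $\mathfrak p$, and its reduction is $r$-isogenous to $\Jac R_{t_0}$. The latter has endomorphism ring $\Z$, so the values $j_1(\mathfrak p)$ are distinct for distinct $r$.

Choose $\sigma\in\Aut(k/k_1)$ with $\sigma\mathfrak p=\mathfrak p$ and $\sigma t=b/(at)$. By Step 1, the kernels of $\varphi$ and $\sigma(\varphi)\circ\theta$ have the same reduction at $\mathfrak p$, so they are equal. Hence $\sigma j_1=j_1$; that is, $\sigma$ lies in the inertia group of $\mathfrak p$ over $k_1(j_1)$. The two isogenies then have the same target and the same reduction, so they coincide. Consequently, $\sigma z_r$ is a translate of $(1,1,-1)_\ast z_r$, and
$$
\nu(\sigma z_r)=-\nu(z_r)\neq\nu(z_r).
$$
If $\Lambda$ had finite rank, then $\Aut(k/k_1(j_1))$ would act on it through a finite quotient. This quotient would be ramified above finitely many values of $j_1$ only, which is a contradiction.
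\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Combine Lemma \ref{lem:independence} with Propositions \ref{prop:free} and \ref{prop:rank}. For any $z$, the cycle $\pi_Wz$ is homologically trivial and has the same image in $\Lambda$ as $z$. So $\Griff^2(W)$ surjects onto the free group $\Lambda$.
\end{proof}

\section{Families of cycles on $W\times C$}\label{sec:families}

In this section and the next, we assume that $K$ has finite transcendence degree, and we fix $\ell\neq p$. Let $T$ be a pointed smooth projective curve over $K$ with Jacobian $J_T$, and put
$$
\cV:=H^1(T,\Q_\ell)\otimes H^1(C,\Q_\ell)(1)=\Hom(V_\ell J_T,V_\ell J).
$$
A class $Z\in\CH^3(W\times T\times C)$ has an invariant $\nu(Z)\in\mathbf H^1(K,H\otimes\cV)$.

\begin{proposition}\label{prop:families}
There are an integer $N\geq1$, classes $z_i\in\CH^2(W_k)$, and homomorphisms $f_i\in\Hom(J_T,J)$ such that
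$$
\nu\Bigl(NZ-\sum_iz_i\times f_i\Bigr)=0.
$$
\end{proposition}

Choose an algebraically closed field $k\subset k^+\subset K$ such that the moduli of $C$ form a transcendence basis of $K$ over $k^+$. Choose a finitely generated field $F$ with algebraic closure $k^+$, and a smooth geometrically connected threefold $U$ over $F$ with function field in $K$, over which $T$, $C$, and $Z$ spread out. The Jacobian of $C$ defines a dominant map $U\to A_2$ to the moduli space of principally polarized abelian surfaces. Put $\Pi=\pi_1(U_{k^+})$. By \cite[Section~5]{DM}, the geometric monodromy group of the moduli stack of curves of genus $2$ is $\mathrm{Sp}_4(\Z_\ell)$. In particular, $\Pi$ acts irreducibly on $V_\ell J$.

\begin{lemma}\label{lem:vanishing}
We have $(H\otimes H^1(\Pi,\cV))^{G_F}=0$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Restriction to a complete curve in $A_2$.

The Satake compactification of $A_2$ is a projective threefold over $\F_p$ whose boundary has dimension $1$. Cut it by two hyperplanes whose coefficients $s$ are algebraically independent over $k^+$. The result is a complete curve $\Gamma\subset A_2$, defined over $\F_p(s)$. Let $B^\circ$ be a smooth dense open subset of its reduced preimage in $U$, over the algebraic closure of $k^+(s)$. By Bertini's theorem \cite[Th\'eor\`eme~6.3]{jouanolou}, every connected finite \'etale cover of $U_{k^+}$ remains irreducible over $B^\circ$. Hence
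$$
H^1(\Pi,\cV)\lra H^1(B^\circ,\cV)
$$
is injective. This remains true if we shrink $B^\circ$ or replace it by a finite cover.

Adding a level structure, we find a smooth projective curve $\Gamma'\to\Gamma$ that carries an abelian scheme $\mathcal A$ inducing the map to $A_2$. Both are defined over a finite extension $\kappa$ of $\F_p(s)$. We may assume that $B^\circ$ maps to $\Gamma'$, and that $J$ restricts to the pullback of $\mathcal A$. Let $S^\circ\to B^\circ$ be the family of curves given by $T$. Extend it to a smooth projective surface $S$, fibred over the compactification of $B^\circ$. Let $\cL$ be the lisse sheaf on $S$ obtained by pulling back the relative $H^1$ of $\mathcal A\to\Gamma'$. Then $H^1(B^\circ,\cV)$ is a direct summand of $H^2(S^\circ,\cL(1))$.

All this is defined over a finitely generated field $F'$ that contains $F$ and $\kappa$. The $j_i$ are algebraically independent over $\kappa$, so $F'$ has a cuspidal valuation $v$ that is trivial on $\kappa$. It suffices to show that $H^2(S^\circ,\cL)$ satisfies the hypothesis of Lemma \ref{lem:echelon} at $v$. We use the exact sequence
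$$
H^2(S,\cL)\lra H^2(S^\circ,\cL)\lra H^3_{S\setminus S^\circ}(S,\cL).
$$

\textbf{Step 2.} The action of inertia.

By de Jong's theorem \cite[Theorem~6.5]{dJ}, after a finite extension of $F'_v$, the surface $S$ has an alteration with a strictly semistable projective model that maps to $\Gamma'$. The group $H^2(S,\cL)$ injects into the cohomology of the alteration, and $\cL$ extends to a lisse sheaf on the model. The sheaves of nearby cycles are therefore $R^q\Psi\Q_\ell\otimes\cL$. They vanish for $q>2$, and inertia acts trivially on them; see \cite{RZ}. Hence $(\sigma-1)^3=0$ on $H^2(S,\cL)$ for all $\sigma$ in an open subgroup of inertia.

The last term of the sequence is dual, up to twist, to a sum of groups $H^1(S_b)\otimes\cL_b^\vee$, where $S_b$ runs through the removed fibres. Since $\Gamma'$ is proper, the corresponding fibres of $\mathcal A$ have good reduction at $v$. So an open subgroup of inertia acts trivially on $\cL_b$, and the last assertion of Lemma \ref{lem:echelon} applies.
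\end{proof}

\begin{lemma}\label{lem:hom}
We have $\cV^\Pi\subset\Hom(J_T,J)\otimes\Q_\ell$.
\end{lemma}

\begin{proof}
Choose a divisorial valuation $w$ of $F(U)$, trivial on $F$, at which $C$ degenerates to a rational curve with two nodes. After finite extensions of $F$ and $F(U)$, both $J_T$ and $J$ have split semistable reduction at $w$, and the reduction of $J$ is a torus. Let $V^t_T\subset V_\ell J_T$ and $V^t\subset V_\ell J$ be the Tate modules of the toric parts. They are the images of $\sigma-1$ for a suitable element $\sigma$ of the inertia group of $w$, which acts through $\Pi$; see \cite[IX]{SGA7}. Restriction thus defines a map
$$
\cV^\Pi\lra\Hom(V^t_T,V^t).
$$
If $h$ lies in its kernel, then the image of $h$ is a $\Pi$-stable subspace of $\ker(\sigma-1)\neq V_\ell J$, and so $h=0$. The decomposition group of $w$ acts trivially on the target, and its image in $G_F$ is open. Hence $\cV^\Pi$ is fixed by an open subgroup of $G_{F(U)}$. The lemma now follows from the Tate conjecture for homomorphisms of abelian varieties over finitely generated fields of odd characteristic, proven by Zarhin \cite{zarhin}.
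\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:families}]
By Lemma \ref{lem:vanishing}, $\nu(Z)\in H^1(U,H\otimes\cV)$ restricts to zero on $\Pi$. So it comes from $H^1(F,H\otimes\cV^\Pi)$. By Lemma \ref{lem:hom}, we can write
$$
\nu(Z)=\sum_i\xi_i\otimes f_i,\qquad\xi_i\in\mathbf H^1(K,H),
$$
where the $f_i$ form a basis of $\Hom(J_T,J)$. Let $g_i\in\Hom(J_T,J)\otimes\Q$ be the dual basis for the intersection form on $T\times C$. Contraction with $g_i$ shows that $\xi_i=\nu(\pr_{W\ast}(Z\cdot g_i))$. So $\xi_i\in\Lambda\otimes\Q$, and it remains to clear denominators.
\end{proof}

\section{Degrees on fibred surfaces}\label{sec:degrees}

Fix a homomorphism $\lambda\colon\Lambda\to\Z$. Let $Y$ be a smooth projective variety over an algebraically closed field $k'\supset k$, and let $y\in\CH^3(W\times Y)$. For a one-cycle $\gamma$ on $Y$, we put
$$
y(\gamma):=\pr_{W\ast}\bigl(y\cdot(W\times\gamma)\bigr)\in\CH^2(W_{k'}),\qquad\deg_y(\gamma):=\lambda(y(\gamma))\in\Z.
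$$
The integer $\deg_y(\gamma)$ depends only on the algebraic equivalence class of $\gamma$. For a morphism $g\colon Y'\to Y$ of smooth projective varieties, the projection formula gives
\begin{equation}\label{eq:projection}
\deg_{g^\ast y}(\gamma)=\deg_y(g_\ast\gamma).
\end{equation}

Now let $k\subset k'\subset K$, where $k'$ is algebraically closed and $K$ has transcendence degree $1$ over $k'$. A \emph{model} is a smooth projective surface $\cC\to B$ over $k'$, fibred over a curve with function field $L\subset K$, whose generic fibre is a form of $C$ over $L$. The models are filtered by domination. A divisor on $\cC$ is \emph{vertical} if it is supported on fibres. Define
$$
\mathcal P_{k'}:=\varinjlim_{\cC}\ \Hom(\NS(\cC),\Z)/\{\text{vertical divisors}\},
$$
where a divisor is regarded as a linear form via the intersection pairing, and the transition maps are dual to pushforward. Let $\mathcal P$ be the product of the groups $\mathcal P_{k'}$ over all $k'$. Taking closures of divisors on $C$ defines a homomorphism $\iota\colon J(K)\to\mathcal P$.

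\begin{lemma}\label{lem:d}
There is a homomorphism $d\colon\CH^3(W\times C)\to\mathcal P$ whose components send $y$ to $\deg_{\bar y}$, where $\bar y\in\CH^3(W\times\cC)$ is any extension of $y$ to a model. It satisfies $d(z\times P)=\lambda(z)\iota(P)$ for $z\in\CH^2(W_k)$ and $P\in J(K)$.
\end{lemma}

\begin{proof}
On a sufficiently large model, two extensions differ by pushforwards of classes $y'\in\CH^2(W\times\tilde D)$, where $\tilde D$ is the normalization of a vertical curve $D$. The fibres $y'_x$ for $x\in\tilde D$ are algebraically equivalent to each other. So the pushforward of $y'$ has degree $\lambda(y'_x)(D\cdot\gamma)$ on $\gamma$, and this linear form is given by a vertical divisor. Together with \eqref{eq:projection}, this shows that $d$ is well defined. The formula for $z\times P$ follows from the definition.
\end{proof}

\begin{lemma}\label{lem:iota}
The map $\iota$ is injective.
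\end{lemma}

\begin{proof}
Let $w$ be a valuation of $K$, trivial and divisorial over $k$, at which $J$ has totally toric reduction. Lifting a transcendence basis of its residue field, we find a field $k'$ as above on which $w$ is trivial. Let $P\in\ker\iota$. Then $P$ extends to a numerically trivial divisor on some model $\cC$ over $k'$. After enlarging $L$ and pushing the divisor forward, we may assume that $\cC$ is semistable, with split reduction at $w$.

A multiple of this divisor lies in the Picard variety of $\cC$. This is a constant abelian variety over $L$, so it has no non-zero homomorphism to $J$. Hence $P$ is torsion. We may therefore assume that $P$ is killed by a prime $r$.

The extension of $P$ has degree zero on all components of the fibre at $w$. So $P$ is an integral point of the identity component of the N\'eron model. By the uniformization of $J$, these points form the group $(\mathcal O_w^\ast)^2$, where $\mathcal O_w$ is the completed valuation ring. If $r=p$, then $P=0$. If $r\neq p$, then $P$ lies in the proper subgroup $\mu_r^2\subset J[r]$ attached to $w$. The automorphisms of $K$ over $k$ that fix the moduli of $C$, combined with isomorphisms between $C$ and its conjugates, act on $J[r]$ through all of $\mathrm{Sp}_4(\F_r)$ by \cite{DM}. Applying the above to the conjugates of $w$, we conclude that $P=0$.
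\end{proof}

For $Z\in\CH^3(W\times T\times C)$ and a divisor class $Q$ on $T$, let $Z(Q)\in\CH^3(W\times C)$ be the image of $Q$ under the correspondence $Z$.

\begin{lemma}\label{lem:null}
If $\nu(Z)=0$, then $d(\pi_CZ(Q))=0$ for all $Q\in J_T(K)$.
\end{lemma}

\begin{proof}
We may assume that $Z$ is reduced. Fix $k'$. Choose semistable models of $T$ and $C$ over a common curve $B$ over $k'$, such that $Z$ is defined over $k'(B)$. Their fibre product has only ordinary double points. Blowing these up gives a smooth projective threefold $Y\to B$. Extend $Z$ to $\bar Z\in\CH^3(W\times Y)$.

\textbf{Step 1.} A multiple of $\deg_{\bar Z}$ is given by a vertical divisor.

Descend $Y$ and $\bar Z$ to a finitely generated field $F\subset k'$. The part of the cycle class of $\bar Z$ that is cut out by $\pi_W$ is a class $c\in H^3(Y_F,H(1))$. Since $Z$ is reduced and $\nu(Z)=0$, the class $c$ vanishes on the complement of a finite union $D$ of fibres. So it lifts to $H^3_D(Y_F,H(1))$.

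We may assume that the components $D_i$ of $D$ are defined over $F$. Over $k'$, the group $H^q_D(Y,\Q_\ell(1))$ is zero for $q<2$ and has the basis $[D_i]$ for $q=2$. For $q=3$, it injects into $H^1$ of the smooth locus of $D$ by semi-purity. By Lemma \ref{lem:echelon}, $(H\otimes H^3_D(Y,\Q_\ell(1)))^{G_F}=0$. The Hochschild--Serre spectral sequence now gives
$$
c=\sum_ic_i\cup[D_i]\qquad\text{with }c_i\in H^1(F,H).
$$
Hence $\nu(\bar Z(\gamma))=\sum_i(D_i\cdot\gamma)c_i$ for every one-cycle $\gamma$ on $Y$. In particular, $\deg_{\bar Z}(\gamma)=0$ whenever $D_i\cdot\gamma=0$ for all $i$. It follows that there are integers $m\geq1$ and $a_i$ such that $m\deg_{\bar Z}(\gamma)=\sum_ia_i(D_i\cdot\gamma)$ for all $\gamma$.

\textbf{Step 2.} Conclusion.

A point $t\in T(K)$ defines a morphism $g\colon\cC\to Y$ from a sufficiently large model, and $g^\ast\bar Z$ extends $Z(t)$. By \eqref{eq:projection} and Step 1, $m\deg_{g^\ast\bar Z}$ is given by the vertical divisor $\sum a_ig^\ast D_i$. Thus the $k'$-component of $d(Z(Q))$ is killed by $m$ for all $Q$. Since $m$ does not depend on $Q$ and $J_T(K)$ is divisible, this component is zero.
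\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:retraction} and Corollaries \ref{cor:no-rep} and \ref{cor:bloch}}

\begin{proof}[Proof of Theorem \ref{thm:retraction}]
Put $X=W\times C$.

\textbf{Step 1.} Construction of $\phi_\lambda$ and regularity on curves.

Assume first that $K$ has finite transcendence degree. Let $T$ be a smooth projective curve, and let $Z\in\CH^3(W\times T\times C)$. Choose $N$, $z_i$, and $f_i$ as in Proposition \ref{prop:families}, and put $f=\sum_i\lambda(z_i)f_i\in\Hom(J_T,J)$. By Lemmas \ref{lem:d} and \ref{lem:null},
$$
d(\pi_CZ(NQ))=\iota(f(Q))\qquad\text{for all }Q\in J_T(K).
$$
Since $J_T(K)$ is divisible, every element of $A^3(X)$ has the form $Z(NQ)$ for some $T$, $Z$, and $Q$. So $d\circ\pi_C$ maps $A^3(X)$ into $\iota(J(K))$. By Lemma \ref{lem:iota}, we may define the homomorphism $\phi_\lambda:=\iota^{-1}\circ d\circ\pi_C$ on $A^3(X)$. It satisfies
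\begin{equation}\label{eq:phi}
\phi_\lambda(Z(NQ))=f(Q).
\end{equation}

In particular, $f$ vanishes on $J_T[N](K)$. For large $r$, the composition of $f$ with the Frobenius $J\to J^{(p^r)}$ therefore vanishes on the group scheme $J_T[N]$. So it equals $Nf'$ for a homomorphism $f'\colon J_T\to J^{(p^r)}$. By \eqref{eq:phi}, $f'$ induces the composition of $Q\mapsto\phi_\lambda(Z(Q))$ with this Frobenius.

\textbf{Step 2.} Independence of the field.

By Proposition \ref{prop:families}, the element $f/N\in\Hom(J_T,J)\otimes\Q$ is characterized by
\begin{equation}\label{eq:trace}
(f/N)\cdot g=\lambda\bigl(\pr_{W\ast}(Z\cdot g)\bigr)\qquad\text{for all }g\in\Hom(J_T,J),
\end{equation}
where the left-hand side is an intersection number on $T\times C$. By \eqref{eq:phi} and \eqref{eq:trace}, $\phi_\lambda$ is compatible with all embeddings of algebraically closed fields over an algebraically closed field of definition of $X$. Passing to the limit, we obtain $\phi_\lambda$ over arbitrary $K$, with the same properties. Taking $T=C$ and $Z=z\times\pi_C$ gives $\phi_\lambda(z\times P)=\lambda(z)P$.

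\textbf{Step 3.} Regularity on arbitrary parameter spaces.

Let $(T,t_0)$ be a smooth pointed $K$-variety, and let $Z\in\CH^3(T\times X)$. For a point $t$ of $T$ with values in an algebraically closed extension of $K$, put $h(t)=\phi_\lambda(Z_t-Z_{t_0})$. Let $\Omega$ be an algebraic closure of $K(T)$, and let $\eta\in T(\Omega)$ be the generic point. By Step 2, $h(\eta)$ is invariant under $\Aut(\Omega/K(T))$. So its image in some $J^{(p^r)}$ defines a rational map $g\colon T\dashrightarrow J^{(p^r)}$, which is a morphism because $T$ is smooth. We identify the geometric points of $J$ and $J^{(p^r)}$ via Frobenius. By Step 2, $h$ and $g$ agree at every geometric point above the generic point of $T$.

Let $t\in T(K)$. Choose a smooth connected curve $D\to T_\Omega$ whose image contains $t_0$, $t$, and $\eta$. The generic point of $D$ lies above the generic point of $T$. By Steps 1 and 2, $h|_D$ is induced, over all algebraically closed extensions of $\Omega$, by a morphism of perfections. It agrees with $g|_D$ at the generic point, hence everywhere. Thus $h(t)=g(t)$, and $\phi_\lambda$ is regular up to Frobenius.
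\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:bloch}]
By Theorem \ref{thm:free}, there are reduced classes $z_1,\dots,z_n\in\CH^2(W)$ and homomorphisms $\lambda_1,\dots,\lambda_n\colon\Lambda\to\Z$ with $\lambda_i(z_j)=\delta_{ij}$. By Theorem \ref{thm:retraction}, $(\phi_{\lambda_1},\dots,\phi_{\lambda_n})$ is regular up to Frobenius and sends $\sum z_i\times P_i$ to $(P_1,\dots,P_n)$. This proves the theorem.

The cycle $\sum z_i\times P_i$ is fixed by $\pi_W\times\pi_C$, which acts as zero on $H^5(W\times C,\Q_\ell/\Z_\ell(3))$. Bloch's map commutes with correspondences; see \cite{bloch}. So it kills this cycle whenever the $P_i$ are $\ell$-primary torsion points, which proves the corollary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:no-rep}]
Let $X=W\times C\times\mathbb P^{d-4}$. By the projective bundle formula, there is a correspondence that maps $A^i(X)$ onto $A^3(W\times C)$ for $3\leq i\leq d-1$. By Theorem \ref{thm:main}, $A^i(X)$ thus surjects onto $J(K)^n$ for every $n$, by homomorphisms that are regular up to Frobenius. If $B$ were the target of a universal one, then its perfection would surject onto that of $J^n$. This would give $\dim B\geq2n$ for all $n$, which is impossible.
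\end{proof}

\end{document}
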